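\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\O{{\mathcal O}}
\def\ind{{\rm ind}}
\def\vol{{\rm vol}}
\def\irr{{\rm irr}}
\def\Gal{{\rm Gal}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{An asymptotic formula in van der Waerden's problem\\ for polynomials of even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many irreducible monic integer polynomials of degree $n$ and height at most $H$ have a Galois group smaller than $S_n$? We show, for every even $n\geq 6$, that the answer is $\kappa_nH^{n/2}\log H+\kappa_n'H^{n/2}$ up to a power-saving error, where $\kappa_n>0$ is explicit. Almost all of these polynomials factor over a real quadratic field. For odd $n\geq5$, we bound the contribution of the primitive groups by $O_\epsilon(H^{(n-1)/2+\epsilon})$. The proofs use the uniform Bombieri--Lang theorem of Alp\"oge et al.
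\end{abstract}

\section{Introduction}

Write $\|f\|$ for the largest absolute value of a coefficient of a polynomial $f$. Among the monic $f\in\Z[x]$ of degree $n$ with $\|f\|\leq H$, let $E_n(H)$ count those whose Galois group $G_f$ is not $S_n$, and let $R_n(H)$ count those that are reducible. Then $E_n^\irr(H):=E_n(H)-R_n(H)$ counts the irreducible exceptions.

Chela~\cite{Chela} showed that $R_n(H)\sim c_nH^{n-1}$ for $n\geq3$. Following work of Gallagher~\cite{Gallagher}, Dietmann~\cite{Dietmann}, Chow and Dietmann~\cite{CD}, and others, Bhargava~\cite{Bhargava} proved the conjecture of van der Waerden~\cite{vdw} that
\begin{equation}\label{bh}
E_n(H)=O(H^{n-1}).
\end{equation}
Van der Waerden also expected the irreducible exceptions to be much rarer than the reducible ones. Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin, and Shusterman confirmed this for $n\geq40$, with $E_n^\irr(H)=O(H^{n-1-1/440})$. Entin obtained $E_n^\irr(H)=O(H^{n-3/2}\log H)$ for $n\geq5$ using Bombieri--Lang. (See~\cite[\S1.1]{BP} for both results.) Ben-Porath~\cite{BP} then deduced from the uniform Bombieri--Lang theorem of Alp\"oge et al.\ that
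\begin{equation}
E_n^\irr(H)=O(H^{\lceil n/2\rceil+1})
\end{equation}
for $n\geq 6$. He also reports a formalized proof of $O_\epsilon(H^{\lceil n/2\rceil+\epsilon})$ for $n\geq8$.

Our main result replaces (\ref{bh}) by an asymptotic formula that exhibits the irreducible exceptions.

\begin{theorem}\label{main1}
Let $n\geq6$ be even. There are constants $\kappa_n'\in\R$ and $\delta=\delta(n)>0$ such that
\[
E_n(H)=R_n(H)+\kappa_nH^{n/2}\log H+\kappa_n'H^{n/2}+O(H^{n/2-\delta}),
\]
where
\[
\kappa_n=\frac12\Bigl(\sum_F d_F^{-n/4}\Bigr)\int_{|p|=1}\vol\{q:\|pq\|\leq1\}\,dp.
\]
Here $F$ runs over the real quadratic fields, $d_F$ is the discriminant of $F$, and $p,q$ lie in the Euclidean space $\R^{n/2}$ of real polynomials of degree less than $n/2$.
\end{theorem}

Like those of~\cite{BP}, our theorems rest on the theorem of Alp\"oge et al., whose proof is at present available as a Lean formalization~\cite[Theorem~2.16 and Remark~2.17]{BP}. It enters only through Theorem~\ref{bl} below.

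\medskip\noindent
{\bf Specific Galois groups.}
For $G\subset S_n$, let $N_n(G,H)$ count the monic $f$ as above with Galois group $G$. By a theorem of Jordan, a primitive group other than $S_n$ contains no transposition. This property alone gives the following bound.

\begin{theorem}\label{main2}
Let $n\geq5$, and let $G\subset S_n$ contain no transposition. If $n$ is odd, then $N_n(G,H)=O_\epsilon(H^{(n-1)/2+\epsilon})$. If $n$ is even, then $N_n(G,H)=O(H^{n/2-\delta})$ for some $\delta=\delta(n)>0$.
\end{theorem}

For example, $E_5^\irr(H)=O_\epsilon(H^{2+\epsilon})$, where the previous exponent was $7/2$. The orders of magnitude of the imprimitive contributions are announced in~\cite[Theorem~1.4]{BP}; see~\cite{BBM} for earlier bounds. Combined with them, Theorem~\ref{main2} gives $E_n^\irr(H)=O_\epsilon(H^{(n-1)/2+\epsilon})$ for all odd $n\geq5$. We do not use those announced results elsewhere.

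For odd $n$ we do not determine the true order of $E_n^\irr(H)$. In particular, we do not prove Ben-Porath's conjecture that $N_n(A_n,H)\ll H^{n/4+O(1)}$. For even $n$, we can say which groups produce the main terms.

\begin{corollary}\label{main3}
Let $n\geq6$ be even. For some constants $\lambda_n,\delta>0$, we have
\begin{align*}
N_n(S_{n/2}\wr S_2,H)&\sim\kappa_nH^{n/2}\log H,\\
N_n(S_2\wr S_{n/2},H)&=\lambda_nH^{n/2}+O(H^{n/2-\delta}).
\end{align*}
Thus $100\%$ of the irreducible exceptions have Galois group $S_{n/2}\wr S_2$. The limiting probability that they factor over a given real quadratic field $F$ is proportional to $d_F^{-n/4}$, and these probabilities sum to $1$.
\end{corollary}

The first asymptotic formula of this kind for a transitive group other than $S_n$ was obtained in~\cite{ACDHK}, for non-monic $D_4$-quartics.

\medskip\noindent
{\bf Methods and sketch of proof.}
Let $n=2k$ and $K_f:=\Q[x]/(f)$. We sort the irreducible exceptions into three cases.

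\medskip\noindent{\bf Case I.}
The field $K_f$ has a quadratic subfield $F$. Then $f$ is the norm of a polynomial over $F$. We count lattice points for each $F$ and sum, as Schmidt~\cite{Schmidt} and Widmer~\cite{Widmer} do for points of fixed degree.

\medskip\noindent{\bf Case II.}
The polynomial $f$ is not in Case~I, and is a product of $k$ quadratics from one pencil. These $f$ lie in countably many affine spaces of dimension $k$, and we show that the sum over these spaces converges.

\medskip\noindent{\bf Case III.}
The remaining $f$, which include all those with primitive group, must number $O(H^{k-\delta})$. Following Ben-Porath, we reduce this to showing that an invariant $t(Y)$ is less than $k$ for certain families $Y$ of polynomials. For a family of dimension $m$ without transpositions, his differential forms lead to $t(Y)\leq\min\{m,n+1-m\}$. This just fails when $m=k$ or $k+1$, and the failure reflects the nearby families $g(x^2)$ and $g((x-c)^2)$. Our main new step is to treat these two dimensions. When $m=k$, equality forces $Y$ to be a linear space, and so produces a transposition. When $m=k+1$, we show that equality would make $Y$ tangent to the vector fields $x^l\,d/dx$, $l<m$, acting on the roots. Their Lie brackets then span too large a space.

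\medskip\noindent
{\bf Organization.}
Section~2 defines $t(Y)$, Section~3 relates it to counting, and Section~4 bounds it. Sections~5--7 prove Theorem~\ref{main2}, Theorem~\ref{main1}, and Corollary~\ref{main3}. Implied constants may depend on $n$, and on any variety or $\epsilon>0$ that has been fixed.

\section{Preliminaries on families of polynomials}

A {\it family} of dimension $m\geq1$ is a smooth irreducible complex projective variety $Y$ of dimension $m$, together with a separable polynomial $f=x^n+a_1x^{n-1}+\cdots+a_n$ over $\C(Y)$, such that $\phi=(1:a_1:\cdots:a_n)$ is a morphism that is generically finite onto its image. Let $L$ be the pullback of the hyperplane at infinity, and let $D$ be its support. After blowing up, we assume that $D$ has simple normal crossings. Define the logarithmic Fujita invariant
\[
t(Y):=\inf\{t\in\Q_{>0}: H^0(Y,N(K_Y+D+tL))\neq0\text{ for some }N\geq1\}.
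\]
These spaces of sections do not depend on the model. Since $L$ is big, a positive rational $t$ exceeds $t(Y)$ exactly when $K_Y+D+tL$ is big. We refer to~\cite{Lazarsfeld} for the standard facts about big divisors.

Call the family {\it transposition-free} if $\Gal(f/\C(Y))$ contains no transposition. Galois groups can only shrink under specialization. So this property passes to any subvariety that meets the open set where $f$ is defined and separable.

We test sections one prime divisor $Q\subset Y$ at a time. Choose local coordinates $y_1,\ldots,y_m$ with $Q=\{y_1=0\}$, and put $\partial_1=y_1\partial/\partial y_1$ and $\partial_a=\partial/\partial y_a$ for $a>1$. Let $\tilde K/\C(Y)$ be a finite Galois extension with ramification index $e$ over $Q$. Expand its elements as Laurent series in $y_1^{1/e}$, and let $v$ denote the order in $y_1$. The inertia group is generated by an element $\sigma$ that multiplies $y_1^{1/e}$ by $\exp(2\pi i/e)$. We have
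\begin{equation}\label{der}
v(\partial_ah)\geq v(h),\qquad\text{and}\qquad v(\partial_1h)\geq1/e\ \text{ if }v(h)\geq0.
\end{equation}
For an $m$-form $\omega$ over $\tilde K$, put $v(\omega):=v(\omega(\partial_1,\ldots,\partial_m))$. Let $\lambda$ be the multiplicity of $Q$ in $L$. A product $\omega_1\cdots\omega_N$ that is defined over $\C(Y)$ is a section of $N(K_Y+D+tL)$ if and only if, for every $Q$,
\begin{equation}\label{test}
\frac1N\sum_iv(\omega_i)\geq\begin{cases}1&\text{if }Q\not\subset D,\\-t\lambda&\text{if }Q\subset D.\end{cases}
\end{equation}
If $f=g_1\cdots g_r$ with the $g_i$ monic over $\tilde K$, and $p_i\geq0$ is the largest pole order of a coefficient of $g_i$, then Gauss's Lemma gives
\begin{equation}\label{gauss}
p_1+\cdots+p_r=\lambda.
\end{equation}

The {\it index} of a permutation is the number of letters minus the number of cycles. Transpositions are the only permutations of index $1$. The next lemma is the computation behind the Reid--Tai criterion~\cite{Reid}.

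\begin{lemma}\label{age}
Let $T$ be a square matrix over $\tilde K$ whose entries have $v\geq0$. If $\sigma$ permutes the rows of $T$ by a permutation $\tau$, then $v(\det T)\geq\ind(\tau)/2$.
\end{lemma}

\begin{proof}
Apply the discrete Fourier transform to the rows in each cycle of $\tau$. A cycle of length $l$ gives $l$ rows on which $\sigma$ acts by the $l$ different $l$th roots of unity. The entries of these rows have orders at least $0,1/l,\ldots,(l-1)/l$, respectively, and these numbers sum to $(l-1)/2$.
\end{proof}

\begin{lemma}\label{linear}
Let $V$ be an affine-linear space of monic complex polynomials of degree $n$ whose generic member is separable. If $l=\dim V$ satisfies $l\geq2$ and $2l\geq n-1$, then the Galois group of the generic member contains a transposition.
\end{lemma}

\begin{proof}
After removing the common factor, the span of $V$ is a base-point-free linear system of some degree $n'\leq n$. It maps $\P^1$ with some degree $c$ onto a nondegenerate curve in $\P^l$. That curve has degree $n'/c\geq l$, so $c\leq2$.

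If $c=1$, the monodromy group of a general hyperplane section is $S_{n'}$ \cite[Ch.~III, \S1]{ACGH}. If $c=2$, then $n'=2l$ and the curve is a rational normal curve. A general hyperplane through one branch point of the double cover is transverse to the curve and misses the other branch point. A small loop around the divisor of such hyperplanes exchanges two roots and fixes the others.
\end{proof}

\noindent
When $c=2$, the group also surjects onto $S_l$, and so it is all of $S_2\wr S_l$.

\section{Results on counting integral points}

Let $Z$ be a geometrically irreducible affine variety over $\Q$, and let $\pi:Z\to\A^N$ be a finite morphism. For a closed subset $Z_0$, let $\mathcal N(Z,Z_0;H)$ count the $z\in Z(\Q)\setminus Z_0$ with $\pi(z)\in\Z^N\cap[-H,H]^N$.

\begin{theorem}[Alp\"oge et al.; Ben-Porath]\label{bl}
Let $Y$ be a smooth projective model of $Z$ on which $\pi$ extends to a morphism to $\P^N$, and let $L$ be the pullback of a hyperplane. If $K_Y+\nu L$ is big for an integer $1\leq\nu<\dim Z$, then $\mathcal N(Z,Z_0;H)=O(H^\nu)$ for some proper closed subset $Z_0$.
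\end{theorem}

\noindent
This is~\cite[Proposition~3.6]{BP}. The hypothesis there is that the generic slice of $Z$ by $\nu$ integral linear forms be geometrically irreducible and of general type. For general forms this follows from ours by Bertini's Theorem and adjunction.

Now let $N=n$, and regard $\pi(z)$ as the coefficient vector of a monic polynomial. If the generic such polynomial is separable and $\dim Z\geq1$, we obtain a family $Y$, and we write $t(Z)=t(Y)$. The auxiliary variables in the next proof are taken from~\cite{BP}.

\begin{proposition}\label{count}
For every $\epsilon>0$, there is a proper closed subset $Z_0$ such that $\mathcal N(Z,Z_0;H)=O(H^{t(Z)+\epsilon})$.
\end{proposition}

\begin{proof}
Fix a rational $t>t(Z)$, a nonzero section $\omega$ of some $N(K_Y+D+tL)$, and an integer $\nu>t+1$. Let $b$ be a large integer, and let $h$ be the largest integer with $t+(h+1)/b<\nu$. Then $h\geq\nu$. Give $Z'=Z\times\A^h$ the finite map $(\pi,u_1,\ldots,u_h,u_1^b,\ldots,u_h^b)$. Take a model $(Y',L')$ of $Z'$ that dominates $Y\times(\P^1)^h$.

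Logarithmic forms pull back to logarithmic forms. Hence $\omega\,(du_1\wedge\cdots\wedge du_h)^N$ has poles only along $L'$. Consider a component of $L'$ along which the pullback of $L$ has multiplicity $\lambda$ and $u_j$ has pole order $p_j\geq0$. Its multiplicity in $L'$ is $\lambda'=\max\{\lambda,bp_1,\ldots,bp_h\}$, and the form has pole order at most $N(1+t\lambda+\sum p_j)$. This is at most $N(t+1)\lambda'$ if all the $p_j$ vanish, and at most $N(t+(h+1)/b)\lambda'$ otherwise. Therefore $K_{Y'}+\nu L'$ is big.

By Theorem~\ref{bl}, there are $O(H^\nu)$ points on $Z'$ outside the zero set of some nonzero $P\in\Q[Z][u_1,\ldots,u_h]$. Let $Z_0$ be the zero set of a nonzero coefficient of $P$. Each point counted by $\mathcal N(Z,Z_0;H)$ has $\gg H^{h/b}$ integral lifts with $|u_j|\leq H^{1/b}$ and $P\neq0$. So $\mathcal N(Z,Z_0;H)\ll H^{\nu-h/b}\leq H^{t+2/b}$.
\end{proof}

Let $G\subset S_n$. The map from roots to coefficients factors through a finite morphism $\A^n/G\to\A^n$. A separable polynomial over a field of characteristic $0$ lifts to a point of $\A^n/G$ over that field exactly when its Galois group is conjugate to a subgroup of $G$.

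\begin{corollary}\label{noeth}
Let $\theta>0$, and let $\mathcal S$ be a set of rational points of $\A^n/G$ lying over separable integer polynomials. Suppose that $t(Z)<\theta$ for every irreducible closed $Z\subset\A^n/G$ of positive dimension in which $\mathcal S\cap Z$ is dense. Then, for some $\delta>0$, only $O(H^{\theta-\delta})$ points of $\mathcal S$ lie over polynomials with $\|f\|\leq H$.
\end{corollary}

\begin{proof}
Each such $Z$ is geometrically irreducible, since its rational points are dense. Apply Proposition~\ref{count}, with $\epsilon<\theta-t(Z)$, to each positive-dimensional component $Z$ of the closure of $\mathcal S$. The remaining points have a closure of smaller dimension, and we conclude by induction.
\end{proof}

\section{Bounds on the invariant $t(Y)$}

\subsection{Families of small dimension}

\begin{proposition}\label{small}
Let $Y$ be a family of dimension $m$. Then $t(Y)\leq m$. Moreover, if $m\geq2$, then:
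\begin{enumerate}
\item[{\rm(a)}] $t(Y)\leq m-\frac12$, unless $\phi$ is birational onto a linear space;
\item[{\rm(b)}] $t(Y)\leq m-1$, unless a general point of $Y$ lies on a subvariety that $\phi$ maps birationally onto a linear space of dimension $m-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
A nonzero wedge of $m$ of the $da_i$ is a section of $K_Y+D+mL$, by (\ref{der}) and (\ref{test}). So $t(Y)\leq m$.

For the rest we use a theorem of Kawamata~\cite{Kawamata}: if a dominant morphism $W\to S$ of smooth varieties has as general fiber an irreducible curve $C$, then the logarithmic Kodaira dimensions satisfy $\bar\kappa(W)\geq\bar\kappa(C)+\bar\kappa(S)$.

Let $\ell_1,\ldots,\ell_m$ be general affine-linear functions of the $a_i$, and let $L_1,\ldots,L_m\in|L|$ be the corresponding divisors. Put $W=Y\setminus(D\cup L_1\cup\cdots\cup L_{m-1})$, and map $W$ to the torus $(\C^\times)^{m-1}$ by $(\ell_1,\ldots,\ell_{m-1})$. The general fiber is $C=\Gamma\setminus D$, where $\Gamma$ is the preimage under $\phi$ of a general linear space of codimension $m-1$. By Bertini's Theorem, $\Gamma$ is smooth and irreducible. Let $d=L^m=L\cdot\Gamma$.

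(a) If $d=1$, we are in the excluded case. Suppose $d\geq2$, and let $W'\to W$ be the double cover $w^2=\ell_m$. Its general fiber over the torus is an irreducible curve of Euler characteristic $2\chi(C)-d\leq0$. So $\bar\kappa(W')\geq0$. The norm of a nonzero logarithmic pluricanonical form on $W'$ is a section of a multiple of $K_Y+D+L_1+\cdots+L_{m-1}+\frac12L_m$, as required.

(b) If $C\not\cong\A^1$, then $\bar\kappa(W)\geq0$, and so $t(Y)\leq m-1$. Suppose $C\cong\A^1$. Then $Y$ and its general linear sections are rationally connected, so they have $H^1(\O)=0$. Restricting sections step by step shows that $H^0(Y,L)\to H^0(\Gamma,L)$ is onto and that $h^0(Y,L)=m+d$. Thus $|L|$ maps $Y$ birationally onto a variety $Y_0\subset\P^{m+d-1}$ of minimal degree $d$.

By the classification of del Pezzo and Bertini~\cite{EH}, either $Y_0$ is swept out by linear spaces of dimension $m-1$, or it is a quadric of rank at least $5$, or it is the Veronese surface or a cone over it. In the last two cases $Y_0$ contains no linear space of dimension $m-1$. But $\Gamma$ meets $D$ in a single point, so the hyperplane section of $Y_0$ at infinity is supported on such a space. We are therefore in the first case. Finally, $\phi$ factors through a linear projection whose center misses $Y_0$, and this projection embeds each linear space in $Y_0$.
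\end{proof}

\subsection{Families of large dimension}

Let $\alpha_1,\ldots,\alpha_n$ be the roots of $f$, let $\tilde K$ be the splitting field, and write $f(x)/(x-\alpha_i)=\sum_{j=0}^{n-1}c_{ij}x^j$. For a set $J\subset\{0,\ldots,n-1\}$ of size $n-m$, define an $m$-form $\Omega_J$ by
\[
\Omega_J(\partial_1,\ldots,\partial_m):=\det\bigl(\partial_1\alpha_i,\ldots,\partial_m\alpha_i,\,(c_{ij})_{j\in J}\bigr)_{1\leq i\leq n}.
\]
Up to a common nonzero factor, the $\Omega_J$ are the Pl\"ucker coordinates of the space of polynomials
\begin{equation}\label{defu}
U:=\Bigl\{\sum_i\eta_i\frac{f(x)}{x-\alpha_i}\ :\ \eta\in\tilde K^n,\ \sum_i\eta_i\,d\alpha_i=0\Bigr\},
\end{equation}
which has dimension $n-m$. In particular, they are not all zero. Ben-Porath~\cite{BP} uses such contractions of $d\alpha_1\wedge\cdots\wedge d\alpha_n$ for subgroups of $A_n$. Lemma~\ref{age} extends his estimate to all groups without transpositions.

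\begin{proposition}\label{large}
If $Y$ is transposition-free, then each $\Omega_J^2$ is a section of $2(K_Y+D+(n+1-m)L)$. Hence $t(Y)\leq n+1-m$.
\end{proposition}

\begin{proof}
The Galois group changes $\Omega_J$ only by signs, so $\Omega_J^2$ is defined over $\C(Y)$. We check (\ref{test}). Suppose $Q\not\subset D$. If $e=1$, the first column has $v\geq1$ by (\ref{der}). If $e>1$, then $\sigma$ permutes the rows with index at least $2$, and Lemma~\ref{age} gives $v(\Omega_J)\geq1$.

Suppose $Q\subset D$, and let $p_i\geq0$ be the pole order of $\alpha_i$. Then $v(\partial_a\alpha_i)\geq-p_i$. By (\ref{gauss}), we have $v(c_{ij})\geq-\lambda$ and $\sum p_i=\lambda$. So each term of the determinant has $v\geq-\lambda-(n-m)\lambda$.
\end{proof}

In the critical dimension, the inequality is strict.

\begin{proposition}\label{critical}
Let $n\geq6$ be even, and let $Y$ be a transposition-free family of dimension $m=n/2+1$. Then $t(Y)<n/2$.
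\end{proposition}

\begin{proof}
Note that $4\leq m\leq n-1$. Suppose first that $\phi(Y)$ is not stable under the translations $f(x)\mapsto f(x+c)$. Then $f(x+c)$, with $c$ a new variable, defines a transposition-free family $Y^+$ of dimension $m+1$. Choose the model so that $c:Y^+\to\P^1$ is a morphism. Translation is a linear change of the coefficients, so a general fiber is a model of $Y$ with the same divisor $L$. Restrict to this fiber a nonzero section given by Proposition~\ref{large} on $Y^+$. This shows that $t(Y)\leq n-m<n/2$.

We may therefore assume that $\phi(Y)$ is stable under translations. Then so is the closure $\tilde Z\subset\A^n$ of the image of $(\alpha_1,\ldots,\alpha_n)$, since it is a component of the preimage of $\phi(Y)$ and the group of translations is connected.

We claim that the ratios of the $\Omega_J$ are not all constant. If they were, then (\ref{defu}) would give one fixed space $U_0\subset\C[x]$ at all general points of $\tilde Z$. Translating a point of $\tilde Z$ leaves its tangent space unchanged and translates each $f(x)/(x-\alpha_i)$. So $U_0$ is stable under translation, and hence under differentiation. It must therefore consist of all polynomials of degree less than $n-m$. By Lagrange interpolation, the tangent space of $\tilde Z$ at a general point is then cut out by
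\[
\sum_i\frac{\alpha_i^j}{f'(\alpha_i)}\,d\alpha_i=0\qquad(0\leq j<n-m).
\]
Now $\sum_i\alpha_i^l/f'(\alpha_i)=0$ for $0\leq l\leq n-2$. Thus the vector fields $\xi_l=\sum_i\alpha_i^l\,\partial/\partial\alpha_i$ are tangent to $\tilde Z$ for $0\leq l\leq m-1$. So is the bracket
\[
[\xi_2,\xi_{m-1}]=(m-3)\,\xi_m.
\]
But $\xi_0,\ldots,\xi_m$ are linearly independent wherever the $\alpha_i$ are distinct, while $\dim\tilde Z=m$. This proves the claim.

Put $M=K_Y+D+\frac n2L$. By the claim and Proposition~\ref{large}, the divisor $2M$ has two sections with nonconstant ratio $z$. Blow up so that $z:Y\to\P^1$ is a morphism, and let $\Phi$ be a fiber. Then $2M-\Phi$ is linearly equivalent to an effective divisor.

Each component $Y'$ of a general fiber is a transposition-free family of dimension $n/2$. By Lemma~\ref{linear} and Proposition~\ref{small}(a), we have $t(Y')\leq(n-1)/2$. So $M|_{Y'}$ is big, by adjunction. Hence $M$ is big on the generic fiber, and $M+b\Phi$ is big for large $b$. It follows that $(2b+1)M=(M+b\Phi)+b(2M-\Phi)$ is big, that is, $t(Y)<n/2$.
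\end{proof}

\subsection{Imprimitive families}

Let $n=rs$ with $r,s\geq2$. A point of $\A^n/(S_s\wr S_r)$ is an unordered $r$-tuple of monic polynomials $g_1,\ldots,g_r$ of degree $s$, and it lies over $f=g_1\cdots g_r$. We regard each $g_i$ as a point of $\A^s$. The following is a variant of Ben-Porath's construction with differences of roots.

\begin{proposition}\label{imprim}
Let $Z\subset\A^n/(S_s\wr S_r)$ be a geometrically irreducible closed subvariety over $\Q$ of dimension $m\geq1$. Suppose its generic polynomial $f$ is irreducible over $\Q(Z)$.
\begin{enumerate}
\item[{\rm(a)}] If $m=n$, then $t(Z)\leq s$.
\item[{\rm(b)}] If $m<n$, then $t(Z)<r+s-1$. If moreover the generic $g_1,\ldots,g_r$ are not collinear, then $t(Z)<r+s-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde K$ be generated over $\C(Z)$ by the $n$ coefficients of the $g_i$, and let $\omega$ be a nonzero wedge of the differentials of $m$ of these coefficients. Suppose $m_i$ of them belong to $g_i$. By (\ref{der}), we have $v(\omega)\geq1/e$ if $Q\not\subset D$, and $v(\omega)\geq-\sum m_ip_i$ if $Q\subset D$.

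(a) Here $\omega^2$ is defined over $\C(Z)$, and $\sum m_ip_i=s\lambda$. If $Q\not\subset D$ and $e>1$, then $\sigma$ permutes the $n$ coefficients with index at least $s\geq2$, so $v(\omega)\geq1$ by Lemma~\ref{age}. Thus (\ref{test}) holds with $t=s$.

(b) The Hilbert function of $r$ distinct points increases strictly until it reaches $r$. So there are monomials $\mu_1,\ldots,\mu_r$ on $\A^s$ of degree at most $j$ with $\Delta:=\det(\mu_a(g_i))\neq0$, where $j=r-1$ in general and $j=r-2$ if the points are not collinear.

Suppose $Q\not\subset D$, and let $\tau$ be the permutation of the $g_i$ induced by $\sigma$. It has order $e$. Lemma~\ref{age} gives $v(\Delta\omega)\geq1/e+\ind(\tau)/2\geq1$. If $Q\subset D$, then $v(\Delta\omega)\geq-j\lambda-\sum m_ip_i$.

Take the product of the conjugates of $\Delta\omega$ under $\Gal(f/\Q(Z))$. Each conjugate satisfies the same estimates, with the $m_i$ permuted. The group is transitive on the $g_i$, so the average of $\sum m_ip_i$ is $m\lambda/r$. Hence $t(Z)\leq j+m/r<j+s$.
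\end{proof}

\section{Proof of Theorem~\ref{main2}}

Every family arising from a subvariety of $\A^n/G$ is transposition-free. By Corollary~\ref{noeth}, it suffices to show that such a family $Y$, of dimension $m$, has $t(Y)\leq(n-1)/2$ when $n$ is odd and $t(Y)<n/2$ when $n$ is even.

If $m\leq(n-1)/2$, we use $t(Y)\leq m$. If $m\geq(n+3)/2$, we use Proposition~\ref{large}. Three values of $m$ remain. For $m=n/2$ we use Proposition~\ref{small}(a), and for $m=(n+1)/2$ we use Proposition~\ref{small}(b); in both cases Lemma~\ref{linear} rules out the linear spaces. For $m=n/2+1$ we use Proposition~\ref{critical}. This proves Theorem~\ref{main2}.

\section{Proof of Theorem~\ref{main1}}

Let $n=2k$ with $k\geq3$. We use throughout that $\|gh\|\asymp\|g\|\,\|h\|$ for complex polynomials of bounded degree.

A {\it pencil} is a line $\Lambda=\{A-zB\}$ in the plane of monic quadratics, where $A\in\Z[x]$ is monic of degree $2$, $B\in\Z[x]$ is primitive of degree at most $1$, and $A,B$ have no common root. We say that $f$ {\it comes from} $\Lambda$ if $f=B^kg(A/B)$ for a monic $g\in\Z[z]$ of degree $k$.

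\subsection*{Case I: $K_f$ has a quadratic subfield}

For a quadratic field $F$ of discriminant $d$, let $\mathcal G_F$ be the set of monic $g\in\O_F[x]\setminus\Z[x]$ of degree $k$ with $\|g\bar g\|\leq H$. The map $g\mapsto g\bar g$ is two-to-one from the irreducible $g\in\mathcal G_F$ onto the irreducible $f$ with $\|f\|\leq H$ and $F\subset K_f$.

Identify $\R^k$ and $\C^k$ with spaces of polynomials of degree less than $k$. Then $g-x^k$ is a point of the lattice $\O_F^k$ in one of the regions
\begin{align*}
\mathcal R^+&=\{(p,q)\in\R^k\times\R^k:\|(x^k+p)(x^k+q)\|\leq H\},\\
\mathcal R^-&=\{p\in\C^k:\|(x^k+p)(x^k+\bar p)\|\leq H\},
\end{align*}
according to the sign of $d$. The lattice has covolume $c_F=d^{k/2}$ or $c_F=(|d|/4)^{k/2}$, respectively.

Cut $\mathcal R^+$ into $O(\log H)$ pieces according to the dyadic size of $\|x^k+p\|$. In each piece, every coefficient of $g$ lies in a box $[-T_1,T_1]\times[-T_2,T_2]$ with $T_i\geq1$ and $T_1T_2\asymp H$. For $\mathcal R^-$ we use one piece, and a disc of radius $\asymp H^{1/2}$. Rescale the box or disc to unit size. Then $\O_F$ becomes a plane lattice of covolume $\asymp|d|^{1/2}/H$. Its first minimum is $\gg H^{-1/2}$, because nonzero integers have norm at least $1$ in absolute value. So its second minimum is $\ll(|d|/H)^{1/2}$.

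If a piece meets $\mathcal G_F$, then the box contains both $1$ and an irrational integer. It therefore contains $O(H/|d|^{1/2})$ integers of $F$. Thus
\begin{equation}\label{tail}
\#\mathcal G_F\ll H^k|d|^{-k/2}\log H.
\end{equation}
As $k\geq3$, the fields with $|d|>H^{1/2}$ contribute $O(H^{k-1/4}\log H)$.

Let $|d|\leq H^{1/2}$, so that the second minimum is $O(H^{-1/4})$. Davenport's Lemma~\cite{Davenport} says that the number of integer points in a bounded semialgebraic set of bounded complexity equals its volume, with an error bounded by a constant times $1$ plus the volumes of its proper coordinate projections. Apply it to each piece, in a reduced basis of the rescaled lattice. After removing the $O(H^{k/2})$ polynomials in $\Z[x]$, we get
\begin{equation}\label{perfield}
\#\mathcal G_F=c_F^{-1}\vol(\mathcal R^\pm)+O\bigl(H^{k-1/4}|d|^{-k/2}\log H+H^{k/2}\bigr).
\end{equation}

We must discard the reducible $g$ and the overlaps between fields. In any number field of degree at most $4$, a box with sides at least $1$ and volume $X$ contains $O(X)$ integers. So there are $O(X^{j+\epsilon})$ monic integral polynomials of degree $j$ whose norm has height at most $X$, uniformly in the field. Hence each $\mathcal G_F$ contains $O(H^{k-1+\epsilon})$ reducible polynomials, for a total of $O(H^{k-1/2+\epsilon})$. If $K_f$ contains two quadratic fields with $|d|\leq H^{1/2}$, then $f$ is the norm of a polynomial of degree $k/2$ over one of $O(H)$ biquadratic fields. There are $O(H^{1+k/2+\epsilon})$ such $f$. Both errors are $O(H^{k-1/4})$.

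It remains to compute the volumes. For nonzero real $g$, put $w(g)=\vol\{q\in\R^k:\|gq\|\leq1\}$, which is homogeneous of degree $-k$. Let $I=\int_{|p|=1}w(p)\,dp$. For $|p|\leq H^{1/2}$, the fiber of $\mathcal R^+$ over $p$ has volume $H^kw(x^k+p)(1+O(H^{-1/2}))$. Also $w(x^k+p)=w(p)(1+O(1/|p|))$ for $|p|\geq1$. So the part of $\mathcal R^+$ with $|p|\leq H^{1/2}$ has volume
\[
H^k\bigl(\tfrac12I\log H+C_0+O(H^{-1/2}\log H)\bigr)
\]
for a constant $C_0$. The same holds for the part with $|q|\leq H^{1/2}$.

We must subtract the part where both $|p|$ and $|q|$ are at most $H^{1/2}$, and add the part where both are larger. After scaling by $H^{-1/2}$, these two parts are bounded, and the condition defining $\mathcal R^+$ becomes $\|pq\|\leq1+O(H^{-1/2})$. By homogeneity, each has volume $H^k(C+O(H^{-1/2}))$ for a constant $C$. The same argument applies to $\mathcal R^-$. Therefore
\begin{align*}
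\vol(\mathcal R^+)&=IH^k\log H+C^+H^k+O(H^{k-1/2}\log H),\\
\vol(\mathcal R^-)&=C^-H^k+O(H^{k-1/2}).
\end{align*}
Sum (\ref{perfield}) over $F$ and divide by $2$. The number of $f$ in Case~I is
\begin{equation}\label{case1}
\kappa_nH^k\log H+\kappa_n''H^k+O(H^{k-1/4}\log H),
\end{equation}
where $\kappa_n''=\frac12\sum_FC^\pm/c_F$, the sign being that of $d$.

\subsection*{Case II: $f$ comes from a pencil and is not in Case I}

Given a pencil $\Lambda$, let $A_0=A-z_0B$ be its real point of least Euclidean norm. We may choose $A$ so that $|z_0|\leq1$. Put $\rho=|A_0|\geq1$ and $\beta=|B|\geq1$. A dyadic range of $(\rho,\beta)$ contains $O(\rho\beta^3)$ pencils, since there are $O(\beta^2)$ directions and $O(\rho\beta)$ lines in each.

Let $z_1,\ldots,z_k$ be the roots of $g$, so that $f=\prod(A-z_iB)$. Since $A_0$ is orthogonal to $B$, we have
\[
\|f\|\asymp M_1\cdots M_k,\qquad\text{where } M_i=\max\{\rho,\beta|z_i-z_0|\}.
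\]
So if $\|f\|\leq H$, the coefficient of $z^{k-j}$ in $g(z+z_0)$ is $O(H/\rho^{k-j}\beta^j)$. Choosing the coefficients of $g$ one at a time, we find that the number of $g$ is
\begin{equation}\label{pencilbound}
\ll\prod_{j=1}^k\Bigl(1+\frac H{\rho^{k-j}\beta^j}\Bigr).
\end{equation}
If $f$ is irreducible, then $g$ has nonzero discriminant. Since $|z_i-z_j|\leq2M_iM_j/\rho\beta$, this forces $\rho\beta\ll H^{2/k}$.

Multiply (\ref{pencilbound}) by $\rho\beta^3$ and expand. The term containing $H^k$ is at most $H^k(\rho\beta)^{-2}$. A term containing $H^i$ with $2\leq i<k$ is at most $H^{k-1}$. The other terms are at most $H\rho\beta^2$ or $\rho\beta^3$, and so are $O(H^{7/3})$. Hence, for small fixed $\eta>0$, the pencils with $\rho\beta>H^\eta$ give $O(H^{k-\eta})$ irreducible $f$.

Now let $\rho\beta\leq H^\eta$. The coefficient vectors of the $g$ with $\|f\|\leq H$ are the integer points of a convex set lying in a cube of side $O(H)$ about the origin. Their number is $v_\Lambda H^k+O(H^{k-1+k\eta})$, where
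\[
v_\Lambda=\vol\Bigl\{(b_1,\ldots,b_k)\in\R^k:\Bigl\|\sum_jb_jA^{k-j}B^j\Bigr\|\leq1\Bigr\}\ll\rho^{-3}\beta^{-6}.
\]
By the remark after Lemma~\ref{linear}, the generic polynomial from $\Lambda$ has Galois group $S_2\wr S_k$.

We apply Cohen's form of Hilbert's Irreducibility Theorem~\cite[Theorem~2.1]{Cohen}. For an integer polynomial of bounded degree in $x$ and $k$ parameters, with coefficients at most $P$, it says that all but $O(P^{O(1)}N^{k-1/2}\log N)$ integer specializations of size at most $N$ preserve the Galois group. Summing over our pencils, all but $O(H^{k-1/2+O(\eta)})$ pairs $(\Lambda,g)$ give an $f$ with Galois group $S_2\wr S_k$.

This group has only one nontrivial block system. So such an $f$ is irreducible, is not in Case~I, and determines $\Lambda$. For $\eta$ small enough, the number of $f$ in Case~II is therefore
\begin{equation}\label{case2}
\lambda_nH^k+O(H^{k-\eta}),\qquad\text{where }\lambda_n=\sum_\Lambda v_\Lambda<\infty.
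\end{equation}

\subsection*{Case III: the remaining irreducible exceptions}

If $G_f$ is primitive, then it contains no transposition by Jordan's theorem. By Theorem~\ref{main2}, there are $O(H^{k-\delta})$ such $f$.

Otherwise $G_f\subset S_s\wr S_r$ with $rs=n$ and $s\geq2$. Here $r\geq3$, as we are not in Case~I. Fix $r$ and $s$, and lift each such $f$ to a rational point $\{g_1,\ldots,g_r\}$ of $\A^n/(S_s\wr S_r)$.

If $s=2$, then the $g_i$ are not collinear. Indeed, a line through them would be defined over $\Q$. It would contain an integer point, because the $g_i$ have algebraic integer coefficients. So $g_i=A-z_iB$ with $B$ primitive and the $z_i$ algebraic integers. Since $f$ is separable, $A$ and $B$ would have no common root, and $f$ would come from a pencil.

Let $Z$ be an irreducible subvariety of positive dimension in which these lifts are dense. Its generic polynomial is irreducible over $\Q(Z)$, and its generic $g_i$ are not collinear if $s=2$. We apply Proposition~\ref{imprim}.
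\begin{itemize}
\item If $\dim Z=n$, then $t(Z)\leq s\leq n/3<k$.
\item If $\dim Z<n$ and $s=2$, then $t(Z)<r=k$.
\item If $\dim Z<n$ and $s\geq3$, then $(r-2)(s-2)\geq2$ because $rs$ is even. Hence $t(Z)<r+s-1\leq k$.
\end{itemize}
By Corollary~\ref{noeth}, there are again $O(H^{k-\delta})$ such $f$.

\medskip
Adding (\ref{case1}) and (\ref{case2}) gives Theorem~\ref{main1}, with $\kappa_n'=\kappa_n''+\lambda_n$.

\section{Proof of Corollary~\ref{main3}}

Every $f$ with Galois group $S_2\wr S_k$ lies in Case~II or Case~III, and all but $O(H^{k-\eta})$ of the $f$ in Case~II have this group. This gives the formula for $N_n(S_2\wr S_k,H)$.

Fix a real quadratic field $F$. By (\ref{perfield}), the number of irreducible $f$ that factor over $F$ is asymptotic to $\frac12Id_F^{-k/2}H^k\log H$. With Theorem~\ref{main1}, this gives the stated probabilities.

The proof of (\ref{perfield}) also shows that $\mathcal G_F$ becomes equidistributed modulo any fixed integer as $H\to\infty$. Modulo a split prime $p$, the polynomial $g$ gives a pair of independent monic polynomials over $\F_p$. Fix a pair of cycle types in $S_k$. For large $p$, these polynomials are separable with those factorization types with probability bounded below in terms of $k$. Using more and more split primes, we see that $\Gal(g\bar g/F)$ meets every conjugacy class of $S_k\times S_k$ for $100\%$ of the $g\in\mathcal G_F$. No proper subgroup meets every class, so these $g$ give polynomials with Galois group $S_k\wr S_2$. Summing over $F$, as (\ref{tail}) allows, gives the formula for $N_n(S_k\wr S_2,H)$.

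\end{document}
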